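\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{theoremalph}{Theorem}
\renewcommand*{\thetheoremalph}{\Alph{theoremalph}}
\newtheorem{corollaryalph}[theoremalph]{Corollary}
\newtheorem*{question*}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\cM}{\mathcal M}

\begin{document}

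\title{The Farrell--Jones conjecture for Artin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every Artin group satisfies the Farrell--Jones conjecture in $K$- and $L$-theory, with coefficients and with finite wreath products. In particular, Artin groups have trivial Whitehead groups and satisfy the Novikov conjecture.

The main tool is a combination theorem for groups acting cocompactly on CAT(0) complexes that need not be locally finite, under a chain condition on stabilisers. We apply it to the Deligne complex, which we show to be CAT(0). There the chain condition comes from the intersection properties of parabolic subgroups.

\medskip
\noindent{\footnotesize\emph{Key words.} Artin groups; parabolic subgroups; Farrell--Jones conjecture; CAT(0) complexes.}
\end{abstract}

\section{Introduction}

A finite set $S$ and numbers $m_{st}=m_{ts}\in\{2,3,\dots,\infty\}$, one for each pair of distinct elements of $S$, determine the \textbf{Artin group}
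\[
A_S=\langle\, S\mid \underbrace{sts\cdots}_{m_{st}}=\underbrace{tst\cdots}_{m_{st}}\ \text{ for } m_{st}<\infty\,\rangle .
\]
Its quotient by the squares of the generators is the \textbf{Coxeter group} $W_S$, and $A_S$ is \textbf{of spherical type} when $W_S$ is finite. Each $T\subset S$ generates a copy of $A_T$ \citep{vdL}. The conjugates of these subgroups are the \textbf{parabolic subgroups} of $A_S$.

Parabolic subgroups are the stabilisers in the complexes through which Artin groups are usually studied. A guiding hope of the subject is that these complexes are non-positively curved, so that what is known about the stabilisers can be promoted to the whole group. \citet{CMV} carried this out for intersections of parabolic subgroups in large type. Proofs for all Artin groups of the intersection property, of the solvability of the word problem and of the $K(\pi,1)$-conjecture have since been announced \citep{OAIa,OAIb}, together with an Artin group that is not a CAT(0) group \citep{OAIc}.

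\medskip

The $K(\pi,1)$-conjecture describes the homotopy type of the classifying space of $A_S$. This paper concerns the next step, which is to recover from that space the algebraic $K$- and $L$-theory of the group ring. For a group $G$, a family $\mathcal F$ of subgroups and an additive $G$-category $\mathcal A$ (with involution in the case of $L$-theory), there are \textbf{assembly maps}
\[
H_*^G(E_{\mathcal F}G;\mathbf K_{\mathcal A})\to H^G_*(\mathrm{pt};\mathbf K_{\mathcal A}),\qquad
H_*^G(E_{\mathcal F}G;\mathbf L^{\langle-\infty\rangle}_{\mathcal A})\to H^G_*(\mathrm{pt};\mathbf L^{\langle-\infty\rangle}_{\mathcal A}).
\]
We say that $G$ satisfies the \textbf{Farrell--Jones conjecture} if, for every finite group $\Phi$, all the assembly maps of $G\wr\Phi$ for the family of virtually cyclic subgroups are isomorphisms. This is the full form of the conjecture, for which we refer to \citep{Luck}.

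\begin{question*}
Does every Artin group satisfy the Farrell--Jones conjecture?
\end{question*}

Artin groups of spherical type, and more generally of type FC, do so because they are Helly \citep{HO,Helly}. The conjecture is also known for several affine types \citep{Roushon}, for normally poly-free Artin groups \citep{BKW} and in extra-large type \citep{DMS}. To our knowledge it was open even in large type and in the affine types $\widetilde E_n$. We answer the question in general:

\begin{theoremalph}\label{thmA}
Every Artin group satisfies the Farrell--Jones conjecture.
\end{theoremalph}

The conjecture holds for CAT(0) groups \citep{BL,BLflow,Wegner}, but the natural actions of Artin groups are far from proper. We therefore extend this theorem to non-proper actions on complexes. An action has \textbf{finite height} if there is a bound on the lengths of strictly decreasing chains of pointwise stabilisers of non-empty finite sets. A subgroup is \textbf{elliptic-by-cyclic} if it has a normal subgroup that fixes a point and gives a cyclic, possibly trivial, quotient.

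\begin{theoremalph}\label{thmB}
Let $G$ be a finitely generated group acting cocompactly, by simplicial isometries and with finite height, on a piecewise Euclidean CAT(0) simplicial complex. If the elliptic-by-cyclic subgroups of $G$ satisfy the Farrell--Jones conjecture, then so does $G$.
\end{theoremalph}

The closest earlier results concern acylindrical actions on trees \citep{Knopf}, relatively hyperbolic groups \citep{Bartels} and mapping class groups \citep{BB}. All three rely on negative curvature, whereas Theorem~\ref{thmB} puts no restriction on flats.

The method of Bartels and L\"uck uses properness twice: balls must be compact, and the geodesic flow must be cocompact. We replace the ball of radius $R$ by a compact set that is almost convex and almost invariant. Up to a small error, this set lies in a subcomplex of size doubly exponential in a power of $R$, while geodesics are only controlled with a precision polynomial in $1/R$. We reconcile the two by constructing long covers of the flow whose required precision depends on the size of the subcomplex only through an iterated logarithm. This comes from the colour reduction of \citet{CV}.

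\medskip

To apply Theorem~\ref{thmB} we need the following statement:

\begin{theoremalph}\label{thmC}
The Deligne complex of every Artin group is CAT(0) for the Moussong metric.
\end{theoremalph}

This was conjectured by \citet{CD}, who proved it in dimension two. It follows from the conjecture of \citet{Allcock} on branched covers of finite Coxeter arrangements, for which partial results are in \citep{PP,PP2}. We know of no published proof, so we give a complete one. It deforms the Euclidean metric through the flat metrics of \citet{CHL}, and uses the heat flow to show that this deformation shrinks all distances on the unit sphere.

\medskip

The usual consequences of the Farrell--Jones conjecture now hold for all Artin groups:

\begin{corollaryalph}\label{corD}
Let $G$ be a subgroup of an Artin group.
\begin{itemize}
\item The groups $\mathrm{Wh}(G)$, $\widetilde K_0(\ZZ G)$ and $K_n(\ZZ G)$ for $n<0$ vanish.
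\item We have $K_*(\ZZ G)\cong H_*(BG;\mathbf K(\ZZ))$ and $L_*^{\langle-\infty\rangle}(\ZZ G)\cong H_*(BG;\mathbf L^{\langle-\infty\rangle}(\ZZ))$.
\item The Novikov conjecture holds for $G$, and every closed aspherical manifold of dimension at least $5$ with fundamental group $G$ is topologically rigid.
\end{itemize}
\end{corollaryalph}

Section~\ref{sec:deligne} recalls the Deligne complex and some finiteness properties of geodesics. Theorem~\ref{thmC} is proved in Section~\ref{sec:npc}, and only its statement is used afterwards. Section~\ref{sec:compact} constructs the compact sets and Section~\ref{sec:labels} prepares the covers. Theorems~\ref{thmA} and~\ref{thmB} and Corollary~\ref{corD} are proved in Section~\ref{sec:FJ}. We quote the spherical case of Theorem~\ref{thmA}, but we do not use the announced results mentioned above.

\section{The Deligne complex}\label{sec:deligne}

In this section we define the complex on which an Artin group will act. We then record the properties of geodesics that stand in for local finiteness. Our reference for metric geometry is \citep{BH}.

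\begin{definition}
The \textbf{Deligne complex} $X_S$ is the geometric realisation of the poset of cosets $gA_T$, where $g\in A_S$ and $A_T$ is of spherical type, possibly trivial. The group $A_S$ acts on it with the same finite fundamental domain as $W_S$ has in its Davis complex. The piecewise Euclidean metric of that domain induces the \textbf{Moussong metric} on $X_S$. The stabilisers of points are the parabolic subgroups of spherical type.

For $A_T$ of spherical type, let $C_T\subset\RR^T$ be the closed fundamental chamber of $W_T$. The \textbf{Deligne cone} is $D_T=(A_T\times C_T)/\!\sim$, where $(g,x)\sim(ga,x)$ whenever $a$ lies in the subgroup generated by the elements of $T$ whose reflections fix $x$.
\end{definition}

\begin{theorem}[{\citealp[Section~4.4]{CD}}]\label{thm:CD}
If $D_T$ is CAT(0) for every irreducible $A_T$ of spherical type, then $X_S$ is CAT(0).
\end{theorem}

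A \textbf{$G$-complex} will mean a piecewise Euclidean simplicial complex $X$ on which a group $G$ acts cocompactly by simplicial isometries. After a barycentric subdivision, we may and always will assume that distinct points of a closed simplex lie in distinct orbits. Two simplices in the same orbit are then canonically identified.

\begin{definition}
A \textbf{gallery} is a sequence of closed simplices $\sigma_0,\dots,\sigma_k$ in which consecutive terms intersect. Its \textbf{type} is the list of the orbits of the $\sigma_i$ and of the $\sigma_{i-1}\cap\sigma_i$. Its \textbf{model} is the disjoint union of the $\sigma_i$, with consecutive terms glued along their intersection. The gallery \textbf{carries} a path if the path is a concatenation of paths in $\sigma_0,\dots,\sigma_k$.
\end{definition}

The model depends only on the type, is CAT(0) by the gluing theorem, and has a $1$-Lipschitz map to $X$. A geodesic carried by the gallery therefore lifts to a geodesic of the model.

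\begin{lemma}\label{lem:shapes}
Let $X$ be a CAT(0) $G$-complex. There is a constant $C$ such that the following hold for every $\ell\geq1$.
\begin{enumerate}
\item Every geodesic of length at most $\ell$ is carried by a gallery with at most $C\ell$ terms, taken from a set of at most $C^\ell$ types.
\item If $\sigma,\sigma'$ are simplices at distance at most $\ell$, then the geodesics from $\sigma$ to $\sigma'$ lie in a subcomplex with at most $C^\ell$ simplices. The distance function on $\sigma\times\sigma'$ is semialgebraic, and belongs to a finite list that depends only on $\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first item follows from \citep[Theorem~I.7.28]{BH}, applied to pieces of length $1$. For the second, consider the types given by the first item for the length $\ell+\operatorname{diam}\sigma+\operatorname{diam}\sigma'$. For each of them that is realised by a gallery from $\sigma$ to $\sigma'$, choose one such gallery. The distance on $\sigma\times\sigma'$ is the minimum of the distances in the corresponding models, and these are semialgebraic. Every pair in $\sigma\times\sigma'$ is thus joined by a shortest path inside a chosen gallery. We conclude by uniqueness of geodesics.
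\end{proof}

\section{Non-positive curvature}\label{sec:npc}

This section proves Theorem~\ref{thmC}. Let $W$ be a finite irreducible Coxeter group of rank $n$ and Coxeter number $h$, acting on $V=\CC^n$. Let $M$ be the complement of the mirrors $H=\ker\alpha_H$, so that $\cM=M/W$ has the Artin group $A$ as its fundamental group \citep{Brieskorn}. Let $\pi_H$ be the orthogonal projection onto $H^\perp$. At a point $x\in M$ we set
\[
\Omega(u,v)=\sum_H\frac{\alpha_H(u)}{\alpha_H(x)}\,\pi_H(v),\qquad \nabla_uv=\partial_uv-\kappa\,\Omega(u,v).
\]
For every $\kappa$, the \textbf{Dunkl connection} $\nabla$ is flat, torsion-free and $W$-invariant \citep[Section~2]{CHL}. Put $\kappa_*=2/h$. For $0\leq\kappa<\kappa_*$, put $\nu=1-\kappa/\kappa_*$ and $\beta=1/(\kappa_*-\kappa)$, and let $z$ be the vector field $x/\nu$. As $\sum_H\pi_H=\frac h2\Id$, we have
\begin{equation}\label{eq:euler}
\nabla z=\Id,\qquad\Omega(z,v)=\beta v .
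\end{equation}

We will equip $M$ with a parallel Hermitian metric $g_\kappa$, where $g_0$ is the Euclidean metric. By \eqref{eq:euler}, it is a cone metric with radial field $z$. Let $Y_\kappa$ be the metric completion of the universal cover of $(M,g_\kappa)$. We will deduce Theorem~\ref{thmC} from the following:

\begin{theorem}\label{thm:Y}
The space $Y_\kappa$ is CAT(0) for all $0\leq\kappa<\kappa_*$.
\end{theorem}

We argue throughout by induction on $n$. If $n=1$, then $g_\kappa=|x|^{-2\kappa}|dx|^2$, the function $x^{1-\kappa}$ is a flat coordinate, and $Y_\kappa$ is the cone over $\RR$. Theorem~\ref{thm:Y} and Proposition~\ref{prop:key} below are clear in that case, so we assume $n\geq2$.

\paragraph{A family of flat metrics.} The next two lemmas are essentially in \citep{CHL}; see also \citep{dBP}. We include proofs because we need the dependence on $\kappa$.

For $p\in V\setminus\{0\}$, write its stabiliser as a product $W_p=W_1\times\dots\times W_l$ of irreducible groups. Accordingly $V=V_0\oplus V_1\oplus\dots\oplus V_l$, where $V_0$ is the fixed subspace. Objects attached to $W_i$, for the same value of $\kappa$, carry the index $i$. Recall that $h_i<h$.

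\begin{lemma}\label{lem:chart}
There is a $W_p$-equivariant holomorphic chart $\Psi_\kappa:(V,p)\to(V,0)$, tangent to the identity and analytic in $\kappa\in[0,\kappa_*]$, that carries $\nabla$ to the product $\nabla^p$ of the trivial connection on $V_0$ and the Dunkl connections on $V_1,\dots,V_l$.
\end{lemma}

\begin{proof}
Move the origin to $p$, and let $E$ be the Euler field centred there. View $\Omega$ as a $1$-form with values in $\operatorname{End}V$, and let $\Omega^p$ be the part of the sum coming from the mirrors through $p$. Set
\[
\omega=\begin{pmatrix}\kappa\Omega&dx\\0&0\end{pmatrix},\qquad \omega^p=\begin{pmatrix}\kappa\Omega^p&dx\\0&0\end{pmatrix}.
\]
Both forms satisfy $d\omega=\omega\wedge\omega$. The functions $\omega(E)$ and $\omega^p(E)$ are holomorphic near the origin and take the same value $B$ there. The eigenvalues of $B$ are $0$ and the numbers $\kappa h_i/2<1$, so $\operatorname{ad}B$ has no positive integer eigenvalue. Hence the Fuchsian equation $E\cdot\Gamma=\omega(E)\Gamma-\Gamma\omega^p(E)$ has a unique holomorphic solution with $\Gamma(0)=\Id$. It is analytic in $\kappa$, its last row is $(0,1)$, and its upper right block vanishes to second order.

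The form $\Theta=d\Gamma-\omega\Gamma+\Gamma\omega^p$ satisfies $\Theta(E)=0$ and $d\Theta=\omega\wedge\Theta+\Theta\wedge\omega^p$. Thus $L_E\Theta=\omega(E)\Theta-\Theta\omega^p(E)$. Expand $\Theta$ in homogeneous rational forms. The term of degree $0$ vanishes, and a lowest non-zero term, of degree $j\geq1$, would satisfy $j\Theta_j=[B,\Theta_j]$. So $\Theta=0$, and $\Gamma$ is a gauge equivalence from $\omega^p$ to $\omega$.

A vector field $E'$ preserves $\nabla$ exactly when some matrix $\left(\begin{smallmatrix}*&-E'\\0&0\end{smallmatrix}\right)$ is parallel for $d-[\omega,\cdot\,]$. Since $E$ preserves $\nabla^p$, conjugation by $\Gamma$ gives a $W_p$-equivariant holomorphic field $E'=E+O(|x|^2)$ that preserves $\nabla$. By Poincar\'e's linearisation theorem, a unique chart tangent to the identity takes $E'$ to $E$. This chart is analytic in $\kappa$ and equivariant, so it preserves the mirrors through $p$. In this chart $\nabla$ is invariant under dilations, and therefore equals its own scaling limit $\nabla^p$.
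\end{proof}

In particular, near a point lying on exactly one mirror there are equivariant coordinates $(x_1,y)\in\CC\times\CC^{n-1}$ such that $\zeta=x_1^{1-\kappa}$ and $y$ are flat coordinates. The invariant function $x_1^2$ equals $\zeta^b$, where
\[
b=2/(1-\kappa)\geq2 .
\]

\begin{lemma}\label{lem:form}
There are parallel $W$-invariant Hermitian forms $\langle\cdot,\cdot\rangle$ on $M$, analytic in $\kappa\in[0,\kappa_*]$, with the following properties. For $\kappa<\kappa_*$ the form is positive definite and the holonomy of $\cM$ is irreducible. For $\kappa=\kappa_*$ its kernel is spanned by the vector field $x$, and $\langle x,x\rangle/\nu$ has a positive limit as $\kappa\to\kappa_*$.
\end{lemma}

\begin{proof}
By the local description above, the holonomy of a standard generator $s$ has the form $v\mapsto v-q\,a_s^*(v)a_s$, where $q=e^{\pm i\pi\kappa/2}$ and $a_s^*(a_s)=q+\bar q$. We choose $a_s$ and $a_s^*$ analytic in $\kappa$. Let $\kappa$ be small. If $m_{st}=2$, the commutation relation gives $a_s^*(a_t)=0$. If $m_{st}\geq3$, the central element $(st)^{m_{st}}$ acts as a scalar on the plane spanned by $a_s$ and $a_t$. By continuity, $st$ has eigenvalues $q^2e^{\pm2\pi i/m_{st}}$ there, and taking the trace gives $a_s^*(a_t)a_t^*(a_s)=4\cos^2(\pi/m_{st})$. These identities extend to all $\kappa$. As the Dynkin diagram is a tree, we can rescale so that $a_s^*(a_t)=-2\cos(\pi/m_{st})$ for $s\neq t$.

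The smallest eigenvalue of the symmetric matrix $(a_s^*(a_t))$ is simple and equals $2\cos(\pi\kappa/2)-2\cos(\pi/h)$. So for $\kappa<\kappa_*$ the $a_s$ form a basis and the holonomy is irreducible. They also form a basis for $\kappa=\kappa_*$. Otherwise there would be a non-zero parallel invariant $1$-form, which extends holomorphically to $V$ by the local description and Hartogs' theorem. As $\nabla x=0$, this form would be invariant under dilations, which is impossible.

Now $\langle v,a_s\rangle=a_s^*(v)$ defines a holonomy-invariant form. For $\kappa=\kappa_*$, the vector $x$ is fixed by the holonomy, so it spans the kernel. The last assertion holds because the smallest eigenvalue has a simple zero at $\kappa_*$.
\end{proof}

We let $g_\kappa=\Rea\langle\cdot,\cdot\rangle$, and we define an endomorphism $K$ by $\partial_\kappa\langle u,v\rangle=\langle Ku,v\rangle$.

In the chart $\Psi_\kappa$, Schur's lemma shows that $\langle\cdot,\cdot\rangle$ is the orthogonal sum of a constant form on $V_0$ and multiples of the forms on $V_1,\dots,V_l$. The multiples are positive even for $\kappa=\kappa_*$, as the kernel is fixed by the holonomy. We rescale $V_1,\dots,V_l$ to make them equal to $1$. Similarly $z=z_0+z_1+\dots+z_l$, where $z_0=y_0+p/\nu$ and $y_0$ is the coordinate on $V_0$. The \textbf{reference metric} of the chart is obtained by replacing the form on $V_0$ with the standard one.

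Let $\xi=(\partial_\kappa\Psi_\kappa)\circ\Psi_\kappa^{-1}$, an equivariant holomorphic vector field. Differentiating the product decomposition in $\kappa$ gives
\begin{equation}\label{eq:local}
\Omega=\sum_{i\geq1}\Omega_i-\nabla^2\xi,\qquad K=K_0+\sum_{i\geq1}K_i+\nabla\xi+(\nabla\xi)^*,
\end{equation}
where $K_0$ is a constant endomorphism of $V_0$.

\begin{lemma}\label{lem:xi}
Near $p$, the tensors $\nabla\xi$ and $\nabla^2\xi$ are bounded in the reference metric, uniformly in $\kappa\in[0,\kappa_*]$.
\end{lemma}

\begin{proof}
Near a point on exactly one mirror, equivariance gives $\xi=\zeta f_1(\zeta^b,y)\partial_\zeta+f_2(\zeta^b,y)\partial_y$ with $f_1,f_2$ holomorphic. Since $b\geq2$, both tensors are bounded there. They are holomorphic sections of flat unitary bundles, so their squared norms are plurisubharmonic off the mirrors. Fix a small complex disc centred at the origin and contained in no mirror. Its small translates have their boundaries in a fixed compact set disjoint from the mirrors, and a generic translate avoids the intersections of two mirrors. The maximum principle on these discs gives the bound.
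\end{proof}

\paragraph{An inequality from the heat flow.} The deformation will be governed by the following inequality. For $\kappa=0$ it is just the triangle inequality.

\begin{proposition}\label{prop:key}
For $0\leq\kappa<\kappa_*$ and every tangent vector $v$, we have $|\langle\Omega(v,v),z\rangle|\leq\beta|v|^2$.
\end{proposition}

Fix $\kappa$. The completion $\overline\cM$ of $\cM$ is a cone, which away from its apex is locally isometric to products $V_0\times\overline\cM_1\times\dots\times\overline\cM_l$. In rank one it is a plane cone of angle $2\pi/b\leq\pi$. By induction and the globalisation theorem \citep{BGP}, it is an Alexandrov space of non-negative curvature. Call a singular point \textbf{simple} if it comes from exactly one mirror, and \textbf{deep} otherwise. By induction and homogeneity, inside a bounded set the $\epsilon$-neighbourhood of the singular points has volume $O(\epsilon^2)$, and that of the deep points has volume $O(\epsilon^4)$. In the same way, \eqref{eq:local} and Lemma~\ref{lem:xi} show that $|\Omega|$ is locally in $L^{3/2}$.

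On such a space the heat kernel has Gaussian upper bounds, and non-negative subsolutions of the heat equation satisfy the Caccioppoli and mean value inequalities \citep{KMS,Sturm}. The singular set has zero capacity. Hence these inequalities apply to solutions on $\cM$ with values in a flat unitary bundle, and to subsolutions, \emph{provided they are locally bounded near the singular set}. We write $P_t$ for the heat semigroup of such a bundle, defined by the Friedrichs extension.

\begin{lemma}\label{lem:commute}
If $\psi$ is a smooth compactly supported section of $T^*\otimes T^*\otimes T$, where $T$ is the holomorphic tangent bundle of $\cM$, then $\bar\partial P_t\psi=P_t\bar\partial\psi$.
\end{lemma}

\begin{proof}
Let $u=P_t\psi$. Both $u$ and $\partial_tu$ are bounded, and near the singular set we extend $u$ by zero to negative times. It is enough to show that $\bar\partial u$ is locally bounded near the singular set. Indeed, $\bar\partial u-P_t\bar\partial\psi$ is then a locally bounded solution, bounded in $L^2$ and with zero initial value, so it vanishes by the energy inequality.

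\medskip\noindent\emph{Simple points.} Use the coordinates $(\zeta,y)$. Applying the two inequalities to difference quotients shows that all the $y$-derivatives of $u$ are bounded. By the heat equation, $\partial_\zeta\partial_{\bar\zeta}u$ is bounded too. A component $u'$ of $u$ in the flat frame has the monodromy of $\zeta^a$, for some $a\in\{-2,-1,0,1\}$. On a normal slice, $\partial_{\bar\zeta}u'$ is in $L^2$ and has a bounded $\zeta$-derivative. A Cauchy transform in the coordinate $\zeta^b$ writes it as a bounded function plus an antiholomorphic one with the same monodromy. The latter is a series in the powers $\bar\zeta^{\lambda-1}$ with $\lambda>0$ and $\lambda+a\in b\ZZ$. Since $b\geq2$, no such $\lambda$ lies in $(0,1)$. So $\partial_{\bar\zeta}u'$ is bounded, with estimates that are uniform in $y$ and $t$.

\medskip\noindent\emph{Deep points.} We use induction on the complex codimension $k\geq2$ of the stratum. Let $r$ be the distance to the stratum in a product neighbourhood. By induction $\bar\partial u$ is locally bounded where $r>0$, so the two inequalities on cylinders of radius $r/4$ give $|\bar\partial u|\leq C/r$. Now $\Delta r^{-2}=-4(k-2)r^{-4}\leq0$. Thus, for every $\epsilon>0$, the positive part of $|\bar\partial u|-\epsilon r^{-2}$ is a bounded subsolution. The mean value inequality bounds it by the $L^2$-norm of $\bar\partial u$, independently of $\epsilon$.
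\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
In each fibre of $\bar T^*\otimes T^*\otimes T^*\otimes T$, let $\mathcal K$ be the closed convex cone spanned by the tensors
\[
(w,u,v)\longmapsto\langle e,w\rangle\langle u,e\rangle\langle v,e\rangle\,e,\qquad e\in T .
\]
This field of cones is parallel. Since $P_t$ averages parallel transports along Brownian paths, we have $\dist(P_t\psi,\mathcal K)\leq P_t\dist(\psi,\mathcal K)$. Put $\Omega_t=P_t\Omega$. By the Gaussian bound, $\Omega_1$ is bounded near the apex.

\medskip\noindent\emph{Claim.} The tensor $\bar\partial\Omega_1$ takes its values in $\mathcal K$.

\medskip
Let $\chi=\chi_1\chi_2\chi_3$ be a product of three smooth cut-offs. The first is equal to $1$ on the ball of radius $\rho$, and has bounded support and gradient at most $1$. The second vanishes near the deep points, is equal to $1$ outside their $\epsilon$-neighbourhood, and has gradient $O(1/\epsilon)$. The third is $f(|\delta|/\epsilon')$, where $\delta=\prod_H\alpha_H$ and $f$ increases from $0$ to $1$ on $[1,2]$. As $\Omega$ is holomorphic, Lemma~\ref{lem:commute} gives $\bar\partial P_1(\chi\Omega)=P_1(\bar\partial\chi\otimes\Omega)$.

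The form $\bar\partial\chi_3$ is a bounded non-negative multiple of $\overline{d\log\delta}$. Near a simple point, \eqref{eq:local} gives
\[
d\log\delta=\frac{d\zeta}{(1-\kappa)\zeta}+O(1),\qquad \Omega=\frac{d\zeta\otimes d\zeta\otimes\partial_\zeta}{(1-\kappa)\zeta}+O(1).
\]
So the distance from $\chi_1\chi_2\,\bar\partial\chi_3\otimes\Omega$ to $\mathcal K$ is $O(1/|\zeta|)$, and it tends to $0$ in $L^1$ as $\epsilon'\to0$. The term containing $\bar\partial\chi_2$ tends to $0$ in $L^1$ as $\epsilon\to0$, because $d\chi_2\to0$ locally in $L^3$. The contribution of $\bar\partial\chi_1$ tends to $0$ as $\rho\to\infty$, by the Gaussian bound. Taking the limits in this order proves the claim.

\medskip
Fix $y\in\cM$. The flows of $z$ and $iz$ define a complex ray $\lambda\mapsto\lambda y$, for $\lambda$ near the positive reals, along which we use a parallel frame. These flows are homotheties that preserve the tensor $\Omega$. Hence
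\[
F(\lambda):=\lambda\,\Omega_1(\lambda y)=\Omega_{1/|\lambda|^2}(y).
\]
So $F$ depends only on $r=|\lambda|$. It tends to $0$ as $r\to0$ and to $\Omega(y)$ as $r\to\infty$, and
\[
F'(r)=2\,\partial_{\bar\lambda}F=2r\,(\bar\partial\Omega_1)_{ry}(z,\cdot,\cdot),\qquad\text{where } z=z(y).
\]
By the claim, $\Omega(y)$ is a limit of sums of tensors $\Theta(u,v)=\langle e,z\rangle\langle u,e\rangle\langle v,e\rangle e$. Each of them satisfies $|\langle\Theta(v,v),z\rangle|=\langle\Theta(z,v),v\rangle$. Therefore $|\langle\Omega(v,v),z\rangle|\leq\langle\Omega(z,v),v\rangle=\beta|v|^2$.
\end{proof}

\paragraph{Shrinking the unit sphere.} We now compare different values of $\kappa$ by a flow, in the manner of Moser.

\begin{proposition}\label{prop:shrink}
The unit spheres of the cones $Y_\kappa$ can be identified with a single space $\Sigma$ in such a way that, for some constant $C$, their length metrics satisfy
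\[
\frac{\nu(\kappa')}{\nu(\kappa)}\,d_\kappa\leq d_{\kappa'}\leq d_\kappa\quad\text{for }\kappa\leq\kappa',\qquad\text{and}\qquad d_\kappa\leq C\sqrt{\nu(\kappa)}\;d_0 .
\]
\end{proposition}

\begin{proof}
Consider the $W$-equivariant vector field $U=-\frac12Kz-\beta z$ on $M$, with $\kappa$ as the time. Differentiating the identity $\nabla\langle\cdot,\cdot\rangle=0$ in $\kappa$ gives $\nabla_vK=-\Omega(v,\cdot)-\Omega(v,\cdot)^*$. Together with \eqref{eq:euler} and $\partial_\kappa z=\beta z$, this yields
\begin{equation}\label{eq:moser}
(\partial_\kappa+U)|z|^2=0,\qquad(\partial_\kappa g_\kappa+L_Ug_\kappa)(v,v)=-\beta|v|^2+\Rea\langle\Omega(v,v),z\rangle .
\end{equation}

\noindent\emph{Claim 1.} The flow of $U$ exists, in both directions, throughout $[0,\kappa_*)$.

\medskip
Otherwise, since $|z|$ is preserved, some trajectory accumulates at a point $p\neq0$ of a mirror, at a time $\kappa_1<\kappa_*$. In the charts $\Psi_\kappa$ at $p$ its velocity is $\xi+U$. Put $r^2=\sum_{i\geq1}|z_i|^2$ and $\eta=2\xi-(\nabla\xi+(\nabla\xi)^*)z$. By \eqref{eq:local}, along the trajectory $y_0$ has a bounded derivative and
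\[
\frac d{d\kappa}|z_i|^2=2(\beta_i-\beta)|z_i|^2+\Rea\langle\eta,z_i\rangle\qquad(i\geq1).
\]
By Lemma~\ref{lem:xi}, $\nabla\eta$ is bounded. So the component of $\eta$ normal to $V_0$ has a limit as $r\to0$. This limit is invariant under the local holonomy, hence zero, and the normal component is $O(r)$. Thus $\log r$ also has a bounded derivative. The trajectory therefore stays in the chart at times close to $\kappa_1$ and cannot approach $p$. This proves Claim~1.

\medskip\noindent\emph{Claim 2.} There is $C$, independent of $\kappa$, such that $\Rea\langle\Omega(v,v),z\rangle\leq C|v|^2$ whenever $\Rea\langle v,z\rangle=0$.

\medskip
Write $v=v'+iaz$ with $a\in\RR$ and $\langle v',z\rangle=0$. By \eqref{eq:euler}, replacing $v$ with $v'$ increases the left-hand side by $\beta a^2|z|^2$, so we assume $\langle v,z\rangle=0$. By homogeneity we may work in one of finitely many charts. By Lemma~\ref{lem:form}, the linear form $\langle\cdot,z\rangle$ stays bounded in the reference metric as $\kappa\to\kappa_*$, and its limit is non-zero on the kernel $\CC p$ of the limiting Hermitian form. So the reference norm of $v$ is $O(|v|)$. Claim~2 now follows from \eqref{eq:local}, Lemma~\ref{lem:xi} and Proposition~\ref{prop:key} for the groups $W_i$, since the $\beta_i$ stay bounded.

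\medskip
Pull back the metrics by the flow, which preserves the unit spheres. By \eqref{eq:moser} and Proposition~\ref{prop:key}, the logarithmic derivative of $|v|^2$ lies in $[-2\beta,0]$. By Claim~2 it is at most $C-\beta$ when $v$ is tangent to the sphere. As $\beta=-\partial_\kappa\log\nu$, integration gives the three inequalities on the unit sphere of $M$. They pass to the universal cover and to its completion.
\end{proof}

The last step is a variant of the curve-shortening argument of \citet{Bowditch}.

\begin{proof}[Proof of Theorem~\ref{thm:Y}]
By Berestovskii's theorem \citep[Theorem~II.3.14]{BH}, we must show that $(\Sigma,d_\kappa)$ is CAT(1). The local fundamental groups of $\cM$ inject into $A$ as parabolic subgroups. So away from its apex $Y_\kappa$ is locally isometric to products $V_0\times Y_{1,\kappa}\times\dots\times Y_{l,\kappa}$, which are CAT(0) by induction. Finitely many charts suffice. Hence, for $\kappa$ in a compact subinterval of $[0,\kappa_*)$, all balls of some fixed radius in $(\Sigma,d_\kappa)$ are CAT(1). It follows that every loop in $\Sigma$ is homotopic to one in the regular part, so $\Sigma$ is simply connected.

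Fix $\kappa_0$. Let $\gamma_0,\gamma_1:[0,1]\to\Sigma$ be local geodesics for $d_{\kappa_0}$, with the same endpoints and with speeds at most $\ell<\pi$. We show that they coincide. Join them by a Lipschitz homotopy. By Proposition~\ref{prop:shrink}, there is $\kappa_1\geq\kappa_0$ for which all the paths of this homotopy have speed at most $\ell$. Choose $k$ so large that balls of radius $10\pi/k$ are CAT(1) for all $\kappa\in[\kappa_0,\kappa_1]$.

For $\tau<\pi/k$, let $\mathcal C(\kappa,\tau)$ be the set of chains $x_0,\dots,x_k$ with the given endpoints and with $d_\kappa(x_i,x_{i+1})\leq\tau$. Call two chains equivalent if they are joined by a Lipschitz path in this set. Let $B$ be the map that replaces each interior $x_i$ by the midpoint of its neighbours, first for odd $i$ and then for even $i$. It sends every chain to an equivalent one. By comparison with the sphere, the midpoint of two points at distance at most $2\tau$ moves at most $1/(2\cos\tau)$ times as fast as either of them. Therefore $B$ contracts the lengths of paths in $\mathcal C(\kappa,\tau)$, measured in the metric
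\[
\max_{0<i<k}\frac{d_\kappa(x_i,x_i')}{\sin(i\pi/k)},
\]
by the factor $\cos(\pi/k)/\cos\tau<1$. So the iterates of a chain converge, along a path of finite length, to a chain lying on a local geodesic. Moreover, two chains are equivalent if and only if they have the same limit. This last condition does not involve $\tau$.

The chains $(\gamma_0(i/k))$ and $(\gamma_1(i/k))$ belong to $\mathcal C(\kappa,\ell/k)$ for every $\kappa\in[\kappa_0,\kappa_1]$, because the metrics decrease. They are equivalent for $\kappa=\kappa_1$. Fix $\tau'\in(\ell/k,\pi/k)$. By Proposition~\ref{prop:shrink}, there is $\epsilon>0$ such that equivalence in $\mathcal C(\kappa',\ell/k)$ implies equivalence in $\mathcal C(\kappa,\tau')$ for $\kappa'-\epsilon\leq\kappa\leq\kappa'$. This in turn implies equivalence in $\mathcal C(\kappa,\ell/k)$. After finitely many steps, the two chains are equivalent for $\kappa=\kappa_0$. There both are fixed by $B$, so $\gamma_0=\gamma_1$.

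Applying $B$ to almost minimising chains shows that points at distance less than $\pi$ are joined by a geodesic, which is unique by the above. The contraction estimate shows that it varies continuously with its endpoints. By Alexandrov's patchwork \citep[Proposition~II.4.9]{BH}, $(\Sigma,d_{\kappa_0})$ is CAT(1).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmC}]
Let $W=W_T$. The interior of the convex set $C_T+i\RR^T$ lies in $M$. The closure of one of its lifts is a copy of $C_T+i\RR^T$ in $Y_0$, whose translates cover $Y_0$. The stabiliser of a real point $x$ of this copy is generated by the elements of $T$ whose reflections fix $x$. So $(g,x)\mapsto g\cdot x$ defines a $1$-Lipschitz map $D_T\to Y_0$.

If $g\cdot(x+iy)=g'\cdot(x'+iy')$, then $x=x'$, and scaling the imaginary parts to zero shows that $g^{-1}g'$ fixes $x$. So $g\cdot(x+iy)\mapsto(g,x)$ is well defined, and it is a $1$-Lipschitz left inverse. Thus the geodesic space $D_T$ embeds isometrically in $Y_0$, and is CAT(0). We conclude by Theorem~\ref{thm:CD}.
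\end{proof}

\section{Homotopy actions on compact sets}\label{sec:compact}

Here we build the compact spaces that replace large balls. In this section and the next, $X$ is a CAT(0) $G$-complex of dimension $d_X$ with a base vertex $o$, and $\mathcal S$ is a finite symmetric generating set of $G$ containing the identity $e$. The construction depends on a large integer $R$.

For $s\geq0$, let $c_s(x)$ be the point of $[o,x]$ at distance $\exp(-s/R)\,d(o,x)$ from $o$. Then $c_sc_{s'}=c_{s+s'}$, and convexity of the metric gives
\begin{equation}\label{eq:contract}
d(c_sx,c_sy)\leq\exp(-s/R)\,d(x,y),\qquad d(gc_sx,c_sgx)\leq s\,d(o,go)/R .
\end{equation}

We do not know whether convex hulls of finite sets are compact. The following lemma replaces the projection onto such a hull.

\begin{lemma}\label{lem:proj}
Let $B$ be a compact subset of a finite subcomplex, with $o\in B$. There is a continuous map $\pi_B$ from the closed ball of radius $R$ about $o$ into a finite subcomplex, such that $d(\pi_B(x),y)\leq d(x,y)$ for all $y\in B$.
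\end{lemma}

\begin{proof}
The function $p\mapsto\max_{y\in B}\big(d(p,y)^2-d(x,y)^2\big)$ is uniformly convex. So it has a unique minimiser $\pi_B(x)$, which depends continuously on $x$. The minimum is at most $0$, which gives the inequality and shows that $\pi_B(x)$ lies in the ball. Sort the simplices $\sigma$ that meet the ball by their orbit and by the distance function on $\sigma\times B$. By Lemma~\ref{lem:shapes} there are finitely many classes; choose one simplex in each. Some point of a chosen simplex is at the same distance as $\pi_B(x)$ from every point of $B$. By uniqueness, it equals $\pi_B(x)$.
\end{proof}

We define compact sets $\{o\}=B_0\subset B_1\subset\cdots$. Let $B_j'$ be the union of all geodesics between points of $\mathcal SB_j$. If $j\geq R^3$, add to $B_j'$ a finite subcomplex containing the image of $\pi_{B_j}$. Let $B_{j+1}$ be the union of the geodesics from $o$ to $B_j'$.

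By Lemma~\ref{lem:shapes}, each $B_j$ is a semialgebraic subset of a finite subcomplex, say with $n_j$ simplices. For $j<R^3$, the diameter of $B_j$ is $O(j)$, so we can take $n_{j+1}\leq C^{j+1}n_j^2$. Hence, for a constant $C$ independent of $R$,
\begin{equation}\label{eq:size}
n_{R^3}\leq\exp\exp(CR^3).
\end{equation}

\begin{definition}
The \textbf{tapered ball} of radius $R$ is
\[
Z=\{x\in X:\|x\|\leq1\},\qquad\text{where}\quad\|x\|=\sup_{j\geq0}\frac{R+j}{R^2}\,d(x,B_j).
\]
\end{definition}

It lies in the closed ball of radius $R$ about $o$, and within distance $1/R$ of $B_{R^3}$. For $g\in G$, put $\ell(g)=|g|_{\mathcal S}+d(o,go)$.

\begin{lemma}\label{lem:gauge}
Let $x,y\in Z$, $p\in[x,y]$, $s\geq0$ and $g\in G$. Then
\[
\|c_sx\|\leq\exp(-s/R)\|x\|,\qquad\|p\|\leq\exp(1/R)\max(\|x\|,\|y\|),\qquad c_{\ell(g)}(gx)\in Z .
\]
\end{lemma}

\begin{proof}
The first inequality holds for every point of $X$, by \eqref{eq:contract} and because $c_sB_j\subset B_j$. The second follows from convexity, which gives $d(p,B_{j+1})\leq\max(d(x,B_j),d(y,B_j))$ and $d(p,o)\leq\max(d(x,o),d(y,o))$. Let $k=|g|_{\mathcal S}$. Then $d(gx,B_j)\leq d(x,B_{j-k})$ for $j\geq k$, and $d(gx,B_j)\leq R+d(o,go)$ for $j<k$. So $\|gx\|\leq\exp(\ell(g)/R)$, which gives the last assertion.
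\end{proof}

A metric space is \textbf{controlled $N$-dominated} if, for every $\epsilon>0$, its identity map is homotopic, with tracks of diameter at most $\epsilon$, to a map that factors through a finite complex of dimension at most $N$.

\begin{lemma}\label{lem:dominated}
The space $Z$ is compact, contractible and controlled $d_X$-dominated.
\end{lemma}

\begin{proof}
It is closed and totally bounded, and it is star-shaped about $o$. Let $j\geq R^3$ and $s=R/(R+j)$. Move $x\in Z$ radially to $y=c_sx$, and then along a geodesic to $\pi_{B_j}(y)\in B_{j+1}$. Let $p$ be a point of this geodesic. By Lemma~\ref{lem:proj} and convexity, $d(p,B_i)\leq d(y,B_i)$ for $i\leq j$, and $d(p,B_i)\leq d(y,B_{i-1})$ for $i>j$. Hence
\[
\|p\|\leq\Big(1+\frac1{R+j}\Big)\exp(-s/R)\leq1,
\]
so the homotopy stays in $Z$. Its tracks have length at most $s+2R^2/(R+j)$, which tends to $0$ as $j\to\infty$. It ends in $Z\cap B_{j+1}$, which is cut out of $B_{j+1}$ by finitely many inequalities. This compact semialgebraic set can be triangulated, and has dimension at most $d_X$.
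\end{proof}

\begin{definition}[\citealp{Wegner}]
A \textbf{strong homotopy action} of $G$ on $Z$ consists of points $\Psi(g_k,t_k,\dots,g_1,t_1,g_0,x)\in Z$, defined for all $k\geq0$ and $g_i\in G$ and continuous in $t_i\in[0,1]$ and $x\in Z$, such that $\Psi(e,x)=x$ and
\begin{align*}
\Psi(\dots,g_i,0,g_{i-1},\dots)&=\Psi(\dots,g_i,\Psi(g_{i-1},\dots)), & \Psi(e,t_k,g_{k-1},\dots)&=\Psi(g_{k-1},\dots),\\
\Psi(\dots,g_i,1,g_{i-1},\dots)&=\Psi(\dots,g_ig_{i-1},\dots), & \Psi(\dots,g_1,t_1,e,x)&=\Psi(\dots,g_1,x),\\
\Psi(\dots,t,e,t',\dots)&=\Psi(\dots,tt',\dots).
\end{align*}
\end{definition}

\begin{proposition}\label{prop:action}
There is a strong homotopy action of $G$ on $Z$ with the following property. For all $g_0,\dots,g_k$ there is a constant $K$, independent of $R$, such that every point $\Psi(g_k,t_k,\dots,g_0,x)$ lies within $K/R$ of $c_s(g_k\cdots g_0x)$ for some $s\in[0,K]$.
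\end{proposition}

\begin{proof}
A strong homotopy action is an action of the resolution of $G$ constructed by \citet{BV}. This monoid is built by freely attaching one $k$-cube for each word $(g_k,\dots,g_0)$ with no letter $e$. So we may proceed by induction on $k$: for such a word the relations prescribe $\Psi$ on $\partial[0,1]^k\times Z$, and any continuous extension will do.

Set $\Psi(g,x)=c_{\ell(g)}(gx)$. For $k\geq1$, let $f:\partial[0,1]^k\times Z\to Z$ be the prescribed map, and fix a point $u_0$ in the boundary of the cube. View the cube as the cone over its boundary. On the outer half of the radius ending at $u$, follow the path $c_sf(u,x)$ for $0\leq s\leq1$. On the inner half, follow the geodesic from $c_1f(u,x)$ to $c_1f(u_0,x)$. All these points lie in $Z$ by Lemma~\ref{lem:gauge}.

The estimate follows by the same induction. It is preserved under composition, by \eqref{eq:contract}. It is preserved by the extension, because the points $c_s(g_k\cdots g_0x)$ with $s\in[0,K]$ form a geodesic segment, whose neighbourhoods are convex.
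\end{proof}

\section{Labelling geodesics}\label{sec:labels}

We keep the notation of Section~\ref{sec:compact} and assume in addition that the action has finite height. Let $G$ act on $G\times Z$ through the first factor. We think of $(g,x)$ as the geodesic from $gx$ to $go$.

\begin{definition}
Two points $(g,x)$ and $(g',x')$ of $G\times Z$ are \textbf{$K$-close} if $d(go,g'o)\leq K$ and $d(gc_sx,g'c_{s'}x')\leq K/R$ for some $s,s'\in[0,K]$.
\end{definition}

By \eqref{eq:contract}, two points that are $K$-close to a third are $K'$-close to each other, where $K'$ depends only on $K$. This section is devoted to the following result:

\begin{proposition}\label{prop:label}
There is an integer $N$ such that, for every $K$ and all sufficiently large $R$, there is a $G$-equivariant map $\Lambda$ from $G\times Z$ to a $G$-set with elliptic-by-cyclic stabilisers, which takes at most $N$ values on every set of pairwise $K$-close points.
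\end{proposition}

No continuity is required of $\Lambda$. We first encode geodesics by sequences, in a way that is stable under small perturbations. We then label the sequences.

\paragraph{Stable codings.} Every $v\in X$ has a radius $r_v\in(0,\frac1{10})$ such that each closed simplex meeting the open ball $B(v,2r_v)$ contains $v$. We choose $r_v$ invariantly. By cocompactness, there is a finite union of orbits $Q=Q_1\sqcup\dots\sqcup Q_q$ such that the balls $B(v,r_v)$ with $v\in Q$ cover $X$. Let $r$ be the smallest of their radii. A simplex contains at most one point of each orbit, so the balls $B(v,2r_v)$ with $v$ in a given $Q_i$ are pairwise disjoint.

The next lemma is a quantitative counterpart of the induction on dimension in \citep{KR}.

\begin{lemma}\label{lem:threshold}
There is a constant $C$ such that, for every $w\geq1$, there are numbers $\theta_0,\dots,\theta_{2d_X}\in(1,\frac32)$ with the following property. For every geodesic segment $\gamma$ of length at most $2w$, there is an index $j$ such that
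\begin{equation}\label{eq:stable}
|d(v,\gamma)-\theta_jr_v|>C^{-w}\quad\text{for all }v\in Q .
\end{equation}
\end{lemma}

\begin{proof}
Let $\delta=C^{-w}<r/2$. Suppose that a vector $\theta=(\theta_j)$ fails for $\gamma$. Then there are points $v_j\in Q$ with $|d(v_j,\gamma)-\theta_jr_{v_j}|\leq\delta$. Take a gallery carrying $\gamma$, as in Lemma~\ref{lem:shapes}. As $d(v_j,\gamma)<2r_{v_j}$, the point $v_j$ lies in the simplex of the gallery that contains its projection to $\gamma$. So $v_j$ lifts to a point of the model at distance exactly $d(v_j,\gamma)$ from the lifted geodesic.

There are at most $C_1^w$ possibilities for the model with these marked points, for some constant $C_1$. For each of them, since the model is CAT(0), the vector $(d(v_j,\gamma)/r_{v_j})_j\in\RR^{2d_X+1}$ is a uniformly Lipschitz function of the endpoints of $\gamma$. These range over a product of two simplices, of dimension at most $2d_X$. So the $(\delta/r)$-neighbourhood of the image has volume $O(\delta)$. The vectors $\theta$ that fail for some $\gamma$ thus lie in a set of volume $O(C_1^wC^{-w})$, which does not cover the cube if $C$ is large.
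\end{proof}

\paragraph{Markers.} A \textbf{string} is a sequence $(a_i)_{i\in I}$ in $Q$, indexed by a finite interval of integers. The following is an equivariant form of the marker lemma of \citet{Krieger}, made efficient by the method of \citet{CV}.

\begin{lemma}\label{lem:marker}
For every integer $L\geq1$ there is a constant $C$ with the following property. Let $F\subset Q$ have at most $m$ elements, where $m\geq C$. To each string contained in a translate of $F$, and to each of its indices, one can assign a label in a $G$-set with elliptic-by-cyclic stabilisers, so that:
\begin{enumerate}
\item the assignment commutes with the action of $G$ and with shifts of the indices;
\item any $L+1$ consecutive indices receive at most $4$ labels;
\item the label of $i$ depends only on the part of the string within $C(\log\log\log\log m)^C$ places of $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
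Suppose that strictly decreasing chains of pointwise stabilisers have at most $k_0$ members. Call a sequence $(b_j)_{j\in\ZZ}$ in $Q$ \emph{periodic} if there are $g\in G$ and $1\leq p\leq L$ with $b_{j+p}=gb_j$ for all $j$.

\medskip\noindent\emph{Claim.} Two periodic sequences $b,b'$ that agree on $(k_0+2)L^2$ consecutive indices are equal.

\medskip
Taking powers, there are $p\leq L^2$ and $g,g'\in G$ that shift $b$ and $b'$ respectively by $p$ places. Then $g^{-1}g'$ fixes $(k_0+1)p$ consecutive terms of $b$. Let $H_j$ be the pointwise stabiliser of the first $jp$ of them. For some $1\leq j\leq k_0$ we have $H_j=H_{j+1}=H_j\cap gH_jg^{-1}$. The inclusion $H_j\subset gH_jg^{-1}$ is an equality, as otherwise its conjugates would form an infinite chain. So $H_j$ fixes every term of $b$, and so does $g^{-1}g'$. Thus $g'$ shifts both sequences by $p$ places, and the claim follows.

\medskip
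Put $k=(k_0+3)L^2$. Extend the string by a blank symbol fixed by $G$, and consider the blocks $\mathbf a_i=(a_i,\dots,a_{i+k})$ for $i\in I$. Call $i$ \emph{repeating} if $\mathbf a_{i+p}\in G\mathbf a_i$ for some $1\leq p\leq L$. In that case $\mathbf a_i$ contains no blank, and it extends to a periodic sequence, which is unique by the claim. We label $i$ by this sequence, taken up to shift. The stabiliser of this label acts on the sequence through a cyclic group of shifts, so it is elliptic-by-cyclic. By the claim again, repeating indices at distance at most $L$ have the same label.

Form a graph on the remaining indices, joining those at distance at most $L$. Colour $i$ by the orbit of $\mathbf a_i$. This colouring is proper, and its colours belong to a fixed set of size at most $(m+1)^{k+1}$.

Given a proper colouring with colours in a fixed set of size $\mu$, write the colours in binary. Recolour $i$ by the following list, with one entry for each $1\leq p\leq L$. If $i+p$ is a vertex, record the first position at which the colours of $i$ and $i+p$ differ, together with the digit of the colour of $i$ there. Otherwise record a blank. The new colouring is proper, because the $p$-th entries of $i$ and $i+p$ cannot agree. It uses at most $(2\lceil\log_2\mu\rceil+1)^L$ colours. After four rounds, the number of colours is at most a fixed power of $\log\log\log\log m$.

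Go through these colours in order, and declare a vertex to be a \emph{marker} if none of its neighbours is already one. Markers are more than $L$ apart, and every vertex $i$ is within $L$ of a marker. Label $i$ by $a_{i'}\in Q$, where $i'$ is the first marker within $L$ of $i$. The stabiliser of this label fixes a point. An interval of $3L+1$ indices contains at most three markers, which gives the second item. Each round and each colour enlarges the range of dependence by at most $L$, which gives the third.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:label}]
Choose an integer $L\geq(K+2)/r$, put $w=\sqrt{\log R}$, and take the numbers $\theta_j$ of Lemma~\ref{lem:threshold}. Let $F$ be the set of points $v\in Q$ such that $B(v,2r_v)$ meets $B_{R^3}$. These points lie in every subcomplex containing $B_{R^3}$. By \eqref{eq:size}, we can apply Lemma~\ref{lem:marker} with $m=\exp\exp(CR^3)$. The range of dependence is then at most a fixed power of $\log\log R$, which is $o(w)$.

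Let $(g,x)\in G\times Z$. If $d(o,x)\leq\sqrt R$, take the least $i$ such that $gx\in B(v,r_v)$ for some $v\in Q_i$, and set $\Lambda(g,x)=v$.

Otherwise, let $\gamma:[0,2w]\to X$ be the initial segment of the geodesic from $gx$ to $go$. Take the least $j$ satisfying \eqref{eq:stable}, and the least $i$ such that $\gamma(w)\in B(v_0,r_{v_0})$ for some $v_0\in Q_i$. List the points $v\in Q_i$ with $d(v,\gamma)<\theta_jr_v$, in the order in which $\gamma$ meets their disjoint balls. Keep the longest part of this list that contains $v_0$ and whose consecutive terms are at distance at most $L$. Since $\gamma\subset gZ$ lies within $1/R<r/2$ of $gB_{R^3}$, this string is contained in $gF$. Let $\Lambda(g,x)$ be the label of the index of $v_0$. The map $\Lambda$ is equivariant.

Now consider a set of pairwise $K$-close points. For those of the first kind, the points $gx$ are within $3K/\sqrt R<r$ of one another. So they give at most one label for each $i$.

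Take two points of the second kind with the same $i$ and $j$, and with segments $\gamma$ and $\gamma'$. By $K$-closeness there are $t_0,t_0'\in[0,K]$ with $d(\gamma(t_0),\gamma'(t_0'))\leq K/R$. The two geodesics continue for a length at least $\sqrt R-K$, and end within $K$ of each other. By convexity,
\[
d\big(\gamma(t_0+t),\gamma'(t_0'+t)\big)=O\big(Kw/\sqrt R\big)\qquad(0\leq t\leq2w-K).
\]
For large $R$ this is smaller than the margin $C^{-w}$ in \eqref{eq:stable}. So the two lists contain the same points, in the same order, within distance $w/2$ of $\gamma(w)$. This includes everything on which the two labels depend.

The base points $v_0$ and $v_0'$ are within $K+1$ of each other, and the projections to $\gamma$ of distinct terms of the list are at least $r$ apart. So $v_0$ and $v_0'$ lie in the same string, at most $L$ places apart. By Lemma~\ref{lem:marker}, each pair $(i,j)$ contributes at most $4$ labels. We can take $N=q+4q(2d_X+1)$.
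\end{proof}

\section{The Farrell--Jones conjecture}\label{sec:FJ}

We can now prove the remaining statements of the introduction. We use two standard facts \citep{Luck}. First, the groups that satisfy the Farrell--Jones conjecture include $\ZZ$ and are closed under subgroups, finite products and overgroups of finite index. Second, by the transitivity principle, suppose that the assembly maps of a group for a family $\mathcal F$ are isomorphisms, and that the members of $\mathcal F$ satisfy the conjecture. Then its assembly maps for the family of virtually cyclic subgroups are isomorphisms, provided that $\mathcal F$ contains that family.

\paragraph{Groups acting on CAT(0) complexes.} Let $\Psi$ be a strong homotopy action of $G$ on a space $Z$. Fix a finite symmetric set $E\subset G$ containing $e$, and an integer $k$. A \textbf{move} goes from $(g,x)$ to $(ga^{-1}a',x')$, where $a,a'\in E$, whenever
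\[
\Psi(g_k,t_k,\dots,g_0,x)=\Psi(g_k',t_k',\dots,g_0',x')
\]
for some parameters $t_i,t_i'$ and some $g_i,g_i'\in E$ with $a=g_k\cdots g_0$ and $a'=g_k'\cdots g_0'$. The hypothesis of the next theorem is known as strong transfer reducibility.

\begin{theorem}[{\citealp[Theorem~1.1]{BL}; \citealp[Theorem~1.1]{Wegner}}]\label{thm:transfer}
Let $\mathcal F$ be a family of subgroups of $G$ that is closed under overgroups of index two. Suppose that there is $N$ such that, for all $E$, $k$ and $n$, there exist a compact contractible controlled $N$-dominated metric space $Z$, a strong homotopy action of $G$ on $Z$, and a $G$-invariant open cover $\mathcal U$ of $G\times Z$ such that:
\begin{itemize}
\item every point lies in at most $N+1$ members of $\mathcal U$;
\item every member has its stabiliser in $\mathcal F$ and is disjoint from its other translates;
\item the points that can be reached from any given point in $n$ moves lie in a single member.
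\end{itemize}
Then the assembly maps of $G$ for $\mathcal F$ are isomorphisms, in $K$- and $L$-theory and for all coefficients.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thmB}]
Let $\mathcal F$ be the family of virtually elliptic-by-cyclic subgroups. We first verify the hypothesis of Theorem~\ref{thm:transfer}. Let $N\geq d_X$ be as in Proposition~\ref{prop:label}, and fix $E$, $k$ and $n$. We use the tapered ball $Z$, which is admissible by Lemma~\ref{lem:dominated}, with the action of Proposition~\ref{prop:action}.

Let $D$ be the largest pseudometric on $G\times Z$, with values in $[0,\infty]$, such that $D((g,x),(g,x'))\leq R\,d(x,x')$ and such that points related by $n$ moves are at distance at most $1$. By Proposition~\ref{prop:action} and \eqref{eq:contract}, the two ends of a move are $K_0$-close, with $K_0$ independent of $R$. Hence there is $K$, independent of $R$, such that every $D$-ball of radius $3N$ consists of pairwise $K$-close points. Choose $R$ and $\Lambda$ as in Proposition~\ref{prop:label} for this $K$.

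For a label $\lambda$, let $D_\lambda=\min\big(3N,D(\cdot,\Lambda^{-1}(\lambda))\big)$. For a non-empty finite set $\sigma$ of labels, let
\[
U_\sigma=\Big\{\max_{\lambda\in\sigma}D_\lambda<\inf_{\lambda\notin\sigma}D_\lambda\Big\},
\]
where an empty infimum is $3N$. These sets are open, and $gU_\sigma=U_{g\sigma}$. At any point, at most $N$ of the numbers $D_\lambda$ are smaller than $3N$, and one of them is $0$. The sets $\sigma$ such that $U_\sigma$ contains this point are nested and have at most $N$ elements. So the multiplicity is at most $N$, and distinct translates of $U_\sigma$ are disjoint. The stabiliser of a non-empty $U_\sigma$ permutes $\sigma$, so it belongs to $\mathcal F$. Finally, the values $D_\lambda$ at a point, together with $3N$, leave a gap of length at least $3$. If $\sigma$ consists of the labels below this gap, then $U_\sigma$ contains the closed $D$-ball of radius $1$ about the point. So Theorem~\ref{thm:transfer} applies.

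Now let $\Phi$ be a finite group. The group $G\wr\Phi$ is finitely generated, and acts cocompactly on the barycentric subdivision of the CAT(0) complex $X^\Phi$. This action has finite height. Indeed, a pointwise stabiliser meets $G^\Phi$ in a product of pointwise stabilisers, and along a strictly decreasing chain either this product or the image in $\Phi$ decreases. So the above applies to $G\wr\Phi$. A virtually elliptic-by-cyclic subgroup of $G\wr\Phi$ virtually embeds in a finite product of elliptic-by-cyclic subgroups of $G$, and hence satisfies the Farrell--Jones conjecture. The transitivity principle finishes the proof.
\end{proof}

\paragraph{Artin groups.} It remains to check the hypotheses of Theorem~\ref{thmB} for the Deligne complex. They amount to one fact about intersections of parabolic subgroups and one about their normalisers. The first is proved by following a fixed geodesic, as in \citep{MW,CMV}.

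\begin{lemma}\label{lem:height}
The pointwise stabiliser of a non-empty subset of $X_S$ is a parabolic subgroup of spherical type, and the action of $A_S$ on $X_S$ has finite height.
\end{lemma}

\begin{proof}
A parabolic subgroup contained in another is a parabolic subgroup of it \citep[Theorem~1.1]{BP}. So a strictly decreasing chain of parabolic subgroups has at most $|S|+1$ members. It is therefore enough to show that if a parabolic subgroup $P$ fixes a point $x$, then $P\cap\Stab(y)$ is parabolic for every $y\in X_S$.

By Theorem~\ref{thmC}, this intersection fixes the geodesic $[x,y]$. Choose points $x=x_0,\dots,x_k=y$ on it such that the stabilisers of consecutive points are nested. Put $P_0=P$ and $P_{i+1}=P_i\cap\Stab(x_{i+1})$, so that $P_k=P\cap\Stab(y)$. If $P_i$ is parabolic, then $P_i$ and $\Stab(x_{i+1})$ are parabolic subgroups of a common Artin group of spherical type. Their intersection is parabolic by \citep[Theorem~9.5]{CGGW}.
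\end{proof}

\begin{lemma}\label{lem:ebc}
Every elliptic-by-cyclic subgroup of $A_S$ has a subgroup of finite index that embeds in $A_T\times\ZZ$, for some $A_T$ of spherical type.
\end{lemma}

\begin{proof}
Let $H=H_0\langle g\rangle$, where $H_0$ is normal in $H$ and fixes a point. The pointwise stabiliser of the fixed-point set of $H_0$ contains $H_0$ and is normalised by $g$. By Lemma~\ref{lem:height}, we may assume after conjugation that it is a subgroup $A_T$ of spherical type.

The image of $g$ in $W_S$ normalises $W_T$. So it can be written $uw$, where $u\in W_T$ and $w$ has minimal length in its coset $W_Tw=wW_T$. Conjugation by $w$ permutes $T$, and the positive lift $\tilde w\in A_S$ permutes the generators of $A_T$ in the same way \citep[proof of Lemma~2.2]{BP}. Thus $g=g_0\tilde u\tilde w$, where $\tilde u\in A_T$ and where $g_0$ normalises $A_T$ and is trivial in $W_S$. By \citep[Lemma~2.4]{BP}, such an element $g_0$ induces an inner automorphism of $A_T$. Hence some power $g^n$, with $n\geq1$, induces an inner automorphism too. So $A_T\langle g^n\rangle$ either contains $A_T$ with finite index or is isomorphic to $A_T\times\ZZ$. It has finite index in $A_T\langle g\rangle\supset H$.
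\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Artin groups of spherical type are Helly \citep{HO}, and Helly groups satisfy the Farrell--Jones conjecture \citep{Helly}. By Lemma~\ref{lem:ebc}, so do the elliptic-by-cyclic subgroups of $A_S$. By Theorem~\ref{thmC} and Lemma~\ref{lem:height}, we can apply Theorem~\ref{thmB} to the action on $X_S$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corD}]
A finite subgroup of $A_S$ fixes a point of $X_S$, and Artin groups of spherical type are torsion-free \citep{Deligne}. So $G$ is torsion-free, and it satisfies the Farrell--Jones conjecture by Theorem~\ref{thmA}. The three items hold for every such group \citep{BL,Luck}.
\end{proof}

\end{document}
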